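\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{prob}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{algo}{Algorithm}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}

\title[Finding a Union of Arbitrary Subspaces]
{Finding a Union of Arbitrary Subspaces in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Union of subspaces, Subspace segmentation, Gaussian mixtures,
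Statistical queries}

\begin{abstract}
Given unlabeled Gaussian data from $l$ subspaces of $\R^N$, we show that the
subspaces can be recovered in time quasi-polynomial in both $N$ and $l$. The
subspaces may have any dimensions and any intersections, as long as none is
nearly contained in another. Each may carry its own unknown well-conditioned
covariance, and the data may contain small noise and arbitrary outliers.
Earlier bounds for arbitrary subspaces were at least exponential in $l$, even
for isotropic data without noise. The main step finds a normal vector of one
subspace hidden in any bounded mixture of centered Gaussians. We also prove
that without conditioning this step requires exponentially many statistical
queries, even for mixtures with polynomially many components.
\end{abstract}

\maketitle

\section{Introduction}

Many classes of signals are described better by a union of subspaces than by a
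single one \cite{LD08}, and such a model has to be learned from data before it
can be used. For a finite set $\F\subset\R^N$ and a \emph{bundle}
$\mathbf V=\{V_1,\dots,V_l\}$ of subspaces, the quality of the model is
measured by
\begin{equation}\label{cost}
e(\F,\mathbf V)=\sum_{x\in\F}\min_{1\le j\le l}d^2(x,V_j).
\end{equation}
Aldroubi, Cabrelli and Molter \cite{ACM08} proved that \eqref{cost} has a
minimizer among the bundles of subspaces of bounded dimension. They also
proposed an alternating search, observed that it can stop at a local minimum,
and asked about its speed and its dependence on initialization and noise.
Behind these questions lies a more basic one: can the subspaces be found
efficiently, by any method, when there are many of them?

For arbitrary data, deciding whether the minimum of \eqref{cost} is zero is
NP-hard \cite{MT82}. It is therefore customary to let the subspaces be chosen
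by an adversary and to draw the data at random inside each of them. In this
setting sparse subspace clustering \cite{SC12,SEC14} and the alternating search
itself \cite{WLSB22} succeed under bounds on the affinities between the
subspaces, and the algebraic method of \cite{CGKMS23} succeeds under
non-degeneracy conditions. Generalized principal component analysis
\cite{VMS05} allows general arrangements, but it works with all polynomials of
degree $l$ in $N$ variables.

More is known for hyperplanes with isotropic Gaussian data. Chen, Li and Song
\cite{CLS20} obtained a running time subexponential in $l$, and Diakonikolas
and Kane \cite{DK20} made it quasi-polynomial. For some related models there
are now polynomial algorithms \cite{DK24,DDWZ26}. In all of these problems each
component is described by a single vector. When each component has its own
well-conditioned covariance, the algorithm of Li and Liang \cite{LL18} for
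mixtures of regressions is exponential in $l$.

For subspaces of arbitrary dimension the best result we know is due to
Anderson, Bafna, Buhai, Kothari and Steurer \cite{ABBKS24}. For equal weights
they replaced the earlier bound $N^{\mathrm{poly}(l)}$ by
\[
N^{O(1)}\exp\exp\exp\exp\big(\tilde O(l^2)\big).
\]
The difficulty is that the moments reveal only symmetrized tensor powers of the
covariances, and these do not have low rank. To our knowledge no bound
subexponential in $l$ was available, even for isotropic data without noise.

In this paper we recover arbitrary subspaces in time
\[
\exp\big((\log Nl)^{O(1)}\big).
\]
This bound holds when the weights and the separation of the subspaces are at
least inverse polynomial, and the condition number $\kappa$ of the data inside
the subspaces is at most polylogarithmic. Isotropic data have $\kappa=1$. We
allow inverse polynomial noise, and outliers amounting to a constant fraction
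of the smallest component. Without noise and outliers the subspaces are found
exactly, and they form a global minimizer of \eqref{cost}. For fixed $l$ the
algorithm of \cite{ABBKS24} remains asymptotically faster, and it needs no
bound on $\kappa$. The gain here is in the dependence on $l$.

We do not try to decompose the moment tensors. The characteristic function of
a mixture of centered Gaussians is a sum of positive terms, so it stays bounded
below along every normal direction of every subspace. We show that this
positivity survives multiplication by a cutoff that is holomorphic in a tube,
and that such a cutoff can make the Hermite moments of logarithmic degree small
in norm. One of these moments must then be correlated with the direction that
leads to a normal vector.

We also show that this cannot be done without conditioning. There are mixtures
of $N^{O(1)}$ centered Gaussians in which finding a hyperplane of weight
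$N^{-O(1)}$ takes $e^{\Omega(N)}$ statistical queries. The known hard Gaussian
mixtures \cite{DKS17} have nonzero means, and a nontrivial centered mixture
cannot match even four moments of a Gaussian \cite{ABBKS24}. Our construction
therefore hides the hyperplane in a distribution that is not Gaussian.

\subsection{Organization and Contribution}
Section~\ref{model} describes the model and states the recovery results,
Theorems~\ref{main} and~\ref{normal}.

Section~\ref{cutoffs} proves the positivity lemma and constructs the cutoffs.
The construction is a holomorphic version of the polynomial filters of robust
statistics (see \cite{DKS18}).

Section~\ref{search} gives the algorithm. Random contraction of tensors is a
standard rounding device \cite{BKS15}, and the repeated improvement of a
candidate by weakly correlated directions appears in \cite{LL18,CLS20,DDWZ26}.
The Fourier transform was used for hyperplanes in \cite{CLS20}. Our coarse
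covariance estimate is a form of list decoding \cite{DKS18,KSS18}, for which we
include a direct proof.

Section~\ref{lower} proves the lower bound, Theorem~\ref{hard}. Its last step
is the moment matching argument of \cite{DKS17}. The new ingredient is an
identity between mixtures of centered Gaussians.

\section{The Union of Subspaces Model}\label{model}

We write $|\cdot|$ for the Euclidean (Frobenius) norm of a vector, matrix or
tensor, and $\|\cdot\|$ for the operator norm. The orthogonal projection onto
$V$ is $P_V$, and $P_V^\perp=I-P_V$. The centered Gaussian law with covariance
$\Sigma$ is $\gamma_\Sigma$. Algorithms work with real numbers, and may draw
Gaussian variables, evaluate elementary functions and diagonalize symmetric
matrices. All implied constants are absolute.

\begin{definition}
Let $\kappa\ge1$, $\sigma\ge0$, and let $V$ be a nonzero proper subspace of
$\R^N$. A matrix $0\preceq\Sigma\preceq I$ is \emph{$(\kappa,\sigma)$-adapted
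to $V$} if $\Sigma V\subset V$, its eigenvalues on $V$ are at least $1/\kappa$,
and its eigenvalues on $V^\perp$ are at most $\sigma^2$.
\end{definition}

For example, isotropic data on $V$ plus white noise have covariance
$(1-\sigma^2)P_V+\sigma^2I$, which is $(1,\sigma)$-adapted to $V$.

Fix $0<\alpha\le1$. The data are independent samples from a probability measure
$\mu$ such that
\begin{equation}\label{mixture}
d_{TV}(\mu,\mu_0)\le\frac{\alpha}{25},\qquad
\mu_0=\sum_{j=1}^l w_j\gamma_{\Sigma_j},\qquad 0\preceq\Sigma_j\preceq I,
\end{equation}
where the weights $w_j\ge0$ sum to one. The difference between $\mu$ and
$\mu_0$ accounts for outliers.

\begin{prob}\label{p1}
Suppose that $w_j\ge\alpha$ and $\Sigma_j$ is $(\kappa,\sigma)$-adapted to
$V_j$ for every $j$, and that for some $0<\Delta\le1$,
\begin{equation}\label{sep}
\|P_{V_i}^\perp P_{V_j}\|\ge\Delta\qquad(i\ne j).
\end{equation}
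Given $\kappa,\alpha,\Delta$ and $0<\eps<1$, find a bundle
$\mathbf W=\{W_1,\dots,W_l\}$ such that, after reordering,
$\|P_{W_j}-P_{V_j}\|\le\eps$ for all $j$.
\end{prob}

Condition \eqref{sep} asks only that $V_j$ contain one unit vector at distance
at least $\Delta$ from $V_i$. Two of the subspaces may share all but one of
their dimensions.

\begin{theorem}\label{main}
Let $Q=100N\kappa/(\alpha\Delta)$. There is a randomized algorithm that uses
\[
\exp\big((\kappa\log(Q/\eps))^{O(1)}\big)
\]
samples and operations and solves Problem~\ref{p1} with probability at least
$0.9$ in each of the following cases:
\begin{enumerate}
\item $\sigma\le\eps Q^{-14}$;
\item $\mu=\mu_0$, $\sigma\le Q^{-23}$ and $\eps\ge e^{-Q}$.
\end{enumerate}
Furthermore, if $\mu=\mu_0$ and $\sigma=0$, then with probability at least
$0.9$ the subspaces are recovered exactly, using
$\exp((\kappa\log Q)^{O(1)})$ samples and operations.
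\end{theorem}

\begin{remark}
Neither $l$ nor the dimensions need to be known. For every finite set $\F$, a
solution of Problem~\ref{p1} satisfies
$e(\F,\mathbf W)\le e(\F,\mathbf V)+\eps\sum_{x\in\F}|x|^2$. In case (2) the
accuracy $\eps$ may be far below the noise level.
\end{remark}

The theorem will follow from a result about a single component.

\begin{prob}\label{p2}
Suppose only that \eqref{mixture} holds, that $w_1\ge\alpha$, and that
$\Sigma_1$ is $(\kappa,\sigma)$-adapted to $V$. Given $\kappa,\alpha$ and
$0<\delta<1$, find a unit vector within distance $\delta$ of a unit vector
$n\in V^\perp$.
\end{prob}

\begin{theorem}\label{normal}
Let $Q\ge100N\kappa/\alpha$, $L=\kappa\log(Q/\delta)$ and
$B=\sqrt{2\kappa\log(16/\alpha)}$, and assume that $\sigma\le\delta/(4B)$.
There is a randomized algorithm that uses $\exp(L^{O(1)})$ samples and
operations and solves Problem~\ref{p2} with probability at least
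$\exp(-L^{O(1)})$.

Furthermore, fix any unit vectors $b_1,\dots,b_k\in V^\perp$, $k\le1/\alpha$,
which are not given to the algorithm. The bound on the probability remains true
if we also require $|b_i\cdot n|\ge Q^{-2}$ for all $i$.
\end{theorem}

Repeating this algorithm gives a list of size $\exp(L^{O(1)})$ that contains a
solution with high probability.

\section{Smooth Cutoffs and Positivity}\label{cutoffs}

Until Section~\ref{assemble} we work under the hypotheses of
Theorem~\ref{normal}. We replace every sample with $|x|^2>100N/\alpha$ by $0$.
By Markov's inequality, we may then assume that
\begin{equation}\label{bounded}
|x|^2\le Q\ \text{ on the support of }\mu,\qquad d_{TV}(\mu,\mu_0)\le\alpha/20 .
\end{equation}
Put $G=\sqrt{2\log(20/\alpha)}$.

\begin{definition}
A function $\psi:\R^N\to[0,1]$ is a \emph{cutoff} if
$\int\psi\,d\gamma_{\Sigma_1}\ge0.9$ and $\psi$ extends holomorphically to a
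neighborhood of the tube $\{x+iy:|y|\le G\}$, with $|\psi|\le1$ and
$\re\psi\ge0$ on the tube.
\end{definition}

The next lemma is the only place in the proof of Theorem~\ref{normal} where we
use that the other components are centered Gaussians.

\begin{lemma}\label{positive}
If $\psi$ is a cutoff and $a^t\Sigma_1a\le1$, then
$\re\E_\mu[\psi(x)e^{ia\cdot x}]\ge\alpha/4$.
\end{lemma}

\begin{proof}
Let $0\preceq\Sigma\preceq I$, $\tau^2=a^t\Sigma a$ and
$\theta=\min(1,G/\tau)$. Then $|\theta\Sigma a|\le\theta\tau\le G$. Write
$x=\Sigma^{1/2}\xi$ with $\xi$ standard Gaussian, and shift the contour from
$\xi$ to $\xi+i\theta\Sigma^{1/2}a$. This gives
\[
\int\psi(x)e^{ia\cdot x}d\gamma_\Sigma
=e^{-\theta\tau^2+\theta^2\tau^2/2}
\int\psi(x+i\theta\Sigma a)\,e^{i(1-\theta)a\cdot x}d\gamma_\Sigma .
\]
If $\tau\le G$, then $\theta=1$ and the real part is nonnegative. If $\tau>G$,
the modulus is at most $e^{-G^2/2}=\alpha/20$. So the components $j\ne1$
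together contribute at least $-\alpha/20$. Since
$\psi\cos(a\cdot x)\ge\psi-(a\cdot x)^2/2$, the first component contributes at
least $0.4\alpha$. Passing from $\mu_0$ to $\mu$ costs at most $\alpha/10$.
\end{proof}

Given a matrix $0\preceq S\preceq2I$, define the symmetric Hermite tensors
$H_s=H_s^S$ by
\begin{equation}\label{wick}
\exp\big(h\cdot x-\tfrac12h^tSh\big)=\sum_{s\ge0}\ip{H_s(x),h^{\otimes s}} .
\end{equation}
For a cutoff $\psi$ and $y\in\R^N$ set
\[
T_s(y)=\E_\mu\big[\psi(x)e^{iy\cdot x}H_s(x)\big].
\]
By \eqref{bounded}, $|H_s(x)|\le Q^s$ on the support of $\mu$. Hence for
$s\le L^{O(1)}$ an average over $\exp(L^{O(1)})$ fresh samples estimates
$T_s(y)$ with any prescribed error and failure probability of the form
$\exp(-L^{O(1)})$.

\begin{lemma}\label{L2}
If $0\preceq\Sigma\preceq I$ and $A$ is a real symmetric tensor of order $s$,
then $\int\ip{A,H^S_s}^2d\gamma_\Sigma\le(1+|\Sigma-S|)^s|A|^2$.
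\end{lemma}

\begin{proof}
For $S=\Sigma$, \eqref{wick} shows that the integral equals
$|(\Sigma^{1/2})^{\otimes s}A|^2/s!\le|A|^2$. In general \eqref{wick} gives
$\ip{A,H_s^S}=\sum_{k\le s/2}\ip{A_k,H^\Sigma_{s-2k}}$, where $A_k$ is the
contraction of $A$ with $(\Sigma-S)^{\otimes k}/(2^kk!)$. Now use
$|A_k|\le|A||\Sigma-S|^k$ and the triangle inequality.
\end{proof}

Components far from $S$ can make the Hermite moments of $\mu$ as large as
$N^{\Omega(s)}$. A suitable cutoff removes this power of the dimension.

\begin{lemma}\label{filter}
Let $0\preceq S\preceq2I$, $v\in\R^N$, $\rho\ge1$ and an integer
$D\le L^{O(1)}$ be given, and suppose that $|\Sigma_1-S|\le\rho$. With
$\exp(L^{O(1)})$ samples and operations we can construct, with probability at
least $1/2$, a cutoff such that
\[
|T_s(0)|,\ |T_s(v)|\le M^s\quad(0\le s\le D),\qquad
\text{where } 1\le M\le L^{O(1)}\sqrt\rho .
\]
\end{lemma}

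\begin{proof}
Let $p=\lceil\log_2(10Q^D)\rceil$, $Y=4pG$ and $M_0^2=8pY^2(1+\rho)$. For a
real polynomial $f$ let $Jf=(Y^k\nabla^kf)_{k\ge0}$, and let $f^\sharp$ be the
sum of the squares of all entries of $Jf$. It is a polynomial, and
$f^\sharp\ge f^2$ on $\R^N$. We maintain a list $\mathcal P$ of polynomials,
initially empty, and set
\[
\psi=\Big(1+\sum_{f\in\mathcal P}(f^\sharp)^p\Big)^{-1}.
\]
In each round we estimate $T_s(0)$ and $T_s(v)$, $1\le s\le D$, with error at
most $1$. If the real or imaginary part $A$ of one of the estimates has
$|A|>5M_0^s$, we add $f=M_0^{-s}\ip{A/|A|,H_s}$ to $\mathcal P$. Otherwise we
stop, and the required bounds hold with $M=11M_0$.

\emph{The number of rounds.} A new polynomial satisfies
$\E_\mu[\psi|f|]\ge4$, and $|f|\le Q^D$ on the support of $\mu$. Therefore
$\E_\mu[\psi1_{|f|\ge2}]\ge2Q^{-D}$. Adding $f$ decreases $\psi$ everywhere,
and makes it at most $4^{-p}\le Q^{-D}$ where $|f|\ge2$. So $\E_\mu\psi$ drops
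by at least $Q^{-D}$, and $\#\mathcal P\le Q^D$ as long as the estimates are
accurate. We abort if the list becomes longer.

\emph{The first component is kept.} For symmetric $A$, \eqref{wick} gives
$\partial_y\ip{A,H_s}=\ip{A,y\otimes H_{s-1}}$. Applying Lemma~\ref{L2} to each
entry of $Jf$, we get
\[
\int f^\sharp d\gamma_{\Sigma_1}\le(s+1)\big(Y^2(1+\rho)/M_0^2\big)^s\le(4p)^{-s}.
\]
By Gaussian hypercontractivity \cite{Jan97}, a polynomial $g$ of degree at most
$s$ satisfies $\|g\|_{2p}\le(2p-1)^{s/2}\|g\|_2$. Minkowski's inequality then
gives $\|f^\sharp\|_{L^p(\gamma_{\Sigma_1})}\le1/2$. Thus
$\int(1-\psi)\,d\gamma_{\Sigma_1}\le Q^D2^{-p}\le0.1$.

\emph{The extension to the tube.} Taylor's formula says that
$Jf(x+iy)=e^{iZ}Jf(x)$, where $Z$ contracts the block of order $k+1$ with $y/Y$
and puts the result in the block of order $k$. For $|y|\le G$ we have
$\|Z\|\le1/(4p)$. As $Jf(x)$ is real, it follows that
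\[
|f^\sharp(x+iy)-f^\sharp(x)|\le(e^{1/(2p)}-1)f^\sharp(x)\le f^\sharp(x)/p .
\]
So $f^\sharp(x+iy)$ is zero or has argument at most $\pi/(2p)$ in absolute
value, and its $p$-th power has nonnegative real part. Hence
$\re(1/\psi)\ge1$ on the tube, which gives $|\psi|\le1$ and $\re\psi\ge0$.
\end{proof}

\section{Search Algorithm}\label{search}

We say that something \emph{can be obtained} if a randomized procedure that
uses $\exp(L^{O(1)})$ samples and operations produces it with probability at
least $\exp(-L^{O(1)})$. We may compose $L^{O(1)}$ such procedures with uniform
bounds, and we may guess a parameter that has $\exp(L^{O(1)})$ possible values.

\subsection{Descent from Weakly Correlated Tensors}
A nonzero real tensor $T$ of order $s\ge1$ on a Euclidean space is
\emph{$K$-correlated} with a unit vector $u$ if
$|\ip{T,u^{\otimes s}}|\ge K^{-s}|T|$. Necessarily $K\ge1$. An estimate of $T$
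with error at most $|\ip{T,u^{\otimes s}}|/2$ is then $3K$-correlated with $u$.

\begin{lemma}\label{round}
From a tensor of order $s$ that is $K$-correlated with $u$ we can compute, in
time polynomial in its size and with probability at least $\exp(-O(K^2s))$, a
unit vector $y$ with $\ip{y,u}\ge1/(32K)$.
\end{lemma}

\begin{proof}
Write $A(g)$ for the contraction of the first index of a tensor $A$ with $g$.
Let $A_0$ be the given tensor and $A_{k+1}=A_k(g_k)$, where the $g_k$ are
independent standard Gaussian vectors. Put $\lambda=8K$ and
$r_k=|\ip{A_k,u^{\otimes(s-k)}}|/|A_k|$. Call $k<s$ \emph{good} if
$|A_k(u)|\ge|A_k|/\lambda>0$.

Suppose that $r_k>0$ and $k$ is not good. Write $g_k=\xi u+g'$ with
$g'\perp u$. With probability at least $3/4$ we have $|A_k(g')|\le2|A_k|$. With
probability at least $1/2$ the product of $\ip{A_k(g'),u^{\otimes(s-k-1)}}$ and
$\ip{A_k,u^{\otimes(s-k)}}$ is nonnegative. Independently,
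$\xi\in[\lambda,\lambda+1]$ with probability $\exp(-O(K^2))$. When all three
events occur, $|A_{k+1}|\le4|A_k|$ and $r_{k+1}\ge\lambda r_k/4=2Kr_k$. This
cannot happen $s$ times in a row, because $r_0\ge K^{-s}$ and $r_s\le1$. So a
good index exists with probability at least $\exp(-O(K^2s))$.

Guess this index $k$, and contract all indices of $A_k$ but the first with a
standard Gaussian tensor. The resulting vector $y$ satisfies
$\ip{y,u}\ge|A_k|/\lambda$ with probability at least $0.15$, and
$|y|\le4|A_k|$ with probability at least $15/16$. Return $y/|y|$.
\end{proof}

\begin{lemma}\label{descent}
Let $a$ be an unknown point of a closed convex set $\mathcal C$ in a Euclidean
space of dimension at most $N^2$, where projection onto $\mathcal C$ takes
polynomial time. Let $b>0$ and $K\le L^{O(1)}$ be given. Suppose that from
every $v\in\mathcal C$ with $b<|a-v|\le2b$ we can obtain a tensor of order at
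most $L^{O(1)}$ that is $K$-correlated with $(a-v)/|a-v|$. Then from a point of
$\mathcal C$ within $2b$ of $a$ we can obtain one within $b$ of $a$.
\end{lemma}

\begin{proof}
Let $\eta=1/(32K)$. Take $y$ from Lemma~\ref{round} and replace $v$ by the
projection of $v+\eta by$ onto $\mathcal C$. While $|a-v|>b$, a successful step
lowers $|a-v|^2$ by at least $\eta^2b^2$. So at most $\lceil3/\eta^2\rceil$
steps are needed, and we guess their number.
\end{proof}

\subsection{A Coarse Estimate of the Covariance}

\begin{lemma}\label{coarse}
For a known $R\le L^{O(1)}$ we can obtain a matrix $0\preceq S_0\preceq I$ with
$|\Sigma_1-S_0|\le R$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{descent} to $a=\Sigma_1$ and
$\mathcal C=\{0\preceq S\preceq I\}$, starting from $S=0$ and halving the error
$O(\log N)$ times. It suffices to verify its hypothesis for $b\ge R$. So let
$b<|\Sigma_1-S|\le2b$ and $u=(\Sigma_1-S)/|\Sigma_1-S|$. Let $s$ be the least
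even integer with $2^s\ge6/\alpha$. Take the cutoff of Lemma~\ref{filter} for
$v=0$, $\rho=2b$ and $D=2s$, and regard
\[
T=s!\,(2s-1)!!\;T_{2s}(0)
\]
as a tensor of order $s$ on matrices. Then $|T|\le(L^{O(1)}b)^s$. We will show
that $\ip{T,u^{\otimes s}}\ge(b/8)^s$.

Averaging \eqref{wick} over $h\sim\gamma_X$ gives, for small $X\succeq0$,
\[
\sum_k(2k-1)!!\,\ip{H_{2k}(x),X^{\otimes k}}
=\det(I+SX)^{-1/2}\exp\big(\tfrac12x^tX(I+SX)^{-1}x\big).
\]
By analyticity this is an identity of power series in the symmetric matrix $X$.
Put $X=\theta u$, $q=\frac12(x^tux-\tr Su)$ and $\beta=2(1+|ux|)$. We have
$|Su|\le1$ and $u(I+\theta Su)^{-1}=u-\theta u(I+\theta Su)^{-1}Su$. So the
right side equals $e^{\theta q}E(\theta)$, where
\[
|\log E(\theta)|\le|\theta|^2(1+|ux|^2)\qquad(\theta\in\mathbb C,\ |\theta|\le1/2).
\]
Cauchy's estimate on $|\theta|=1/\beta$ bounds the $k$-th Taylor coefficient of
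$E$ by $\beta^k$. Comparing coefficients of $\theta^s$, we get
\begin{equation}\label{pointwise}
s!\,(2s-1)!!\,\ip{H_{2s}(x),u^{\otimes s}}
\ge q^s-\sum_{k=1}^s(s\beta)^k|q|^{s-k}\ge\tfrac12q^s-(3s\beta)^s .
\end{equation}
For the last step consider separately $|q|\ge3s\beta$ and $|q|<3s\beta$.

Under $\gamma_{\Sigma_1}$, the variable $q$ has mean greater than $b/2$ and
variance at most $1/2$. So $q\ge b/4$ with probability at least $0.9$ when
$R\ge9$, and \eqref{bounded} gives
\[
\E_\mu[\psi q^s]\ge(0.8\alpha-\alpha/20)(b/4)^s\ge4(b/8)^s .
\]
To bound the other term in \eqref{pointwise}, note that by \eqref{wick}
\begin{equation}\label{invert}
\frac{(h\cdot x)^s}{s!}=\sum_{k\le s/2}\frac{(h^tSh/2)^k}{k!}
\ip{H_{s-2k}(x),h^{\otimes(s-2k)}} .
\end{equation}
Hence $\E_\mu[\psi\,(h\cdot x)^s]\le3\,s!\,(M|h|)^s$ for all $h$. Average this
over $h=ug$, with $g$ standard Gaussian. Since $\E_g(ug\cdot x)^s\ge|ux|^s$ and
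$\E|ug|^s\le s^{s/2}$, we obtain
$\E_\mu[\psi\,(3s\beta)^s]\le(L^{O(1)}\sqrt b)^s$. This is at most $(b/8)^s$
when $R$ is a sufficiently large fixed power of $L$. Integrating
\eqref{pointwise} against $\psi\,d\mu$ finishes the proof.
\end{proof}

\subsection{Finding a Normal Vector}
The error $R$ is larger than $1$, so $S_0$ need not reveal any normal vector.
We use it to choose the subspace in which we search.

\begin{lemma}\label{space}
Given $S_0$ as in Lemma~\ref{coarse} and $r=\dim V$, we can compute in
polynomial time a subspace $U$ and a matrix $S$ such that, with probability at
least $1/2$,
\[
\kappa^{-1}P_U\preceq S\preceq2I,\qquad|\Sigma_1-S|\le2R+2,
\]
and $U\cap V^\perp$ contains a unit vector $n$ with $|b_i\cdot n|\ge Q^{-2}$
for all $i$.
\end{lemma}

\begin{proof}
Let the columns of $E$ be orthonormal eigenvectors for the $r$ largest
eigenvalues of $S_0$, and let $U_0$ be their span. Raise to $1/\kappa$ those of
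these eigenvalues that are smaller, and call the result $S_1$. The $r$ largest
eigenvalues of $\Sigma_1$ are at least $1/\kappa$, so the Hoffman--Wielandt
inequality gives $|S_1-S_0|\le R$.

Let $\Gamma\in\R^{N\times r}$ and $g\in\R^N$ be independent and standard
Gaussian. Let $U_1$ be the range of $E'=E+\Gamma/(5N)$, and set
\[
U=U_1+\R g,\qquad S=S_1+\kappa^{-1}(P_U-P_{U_0}).
\]
Then $\kappa^{-1}P_U\preceq S\preceq2I$. With probability at least $0.8$ we
have $|\Gamma|^2\le10N^2$ and $|g|^2\le10N$. In that case $\dim U_1=r$,
$\|E'\|\le2$ and $|P_{U_1}-P_{U_0}|^2=2|P_{U_1}^\perp E|^2\le1$. This gives the
bound on $|\Sigma_1-S|$.

Let the columns of $Z$ be an orthonormal basis of $V$. By
\cite[Theorem 3.3]{SST06}, an $r\times r$ matrix with independent Gaussian
entries of variance $\eta^2$ and arbitrary means has an inverse of norm at
least $t$ with probability at most $2.35\sqrt r/(t\eta)$. So
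$\|(Z^tE')^{-1}\|\le120N^{3/2}$ with probability at least $0.9$. The vector
\[
\tilde n=g-E'(Z^tE')^{-1}Z^tg
\]
lies in $U\cap V^\perp$, and on the above events $|\tilde n|\le800N^2$. Given
$\Gamma$ and $Z^tg$, each $b_i\cdot\tilde n$ is Gaussian with variance $1$. So
with probability at least $0.9$ all of them are at least $\alpha/10$ in
absolute value. Take $n=\tilde n/|\tilde n|$.
\end{proof}

The following lemma turns positivity into a direction of descent.

\begin{lemma}\label{halve}
Let $U,S$ satisfy the conclusions of Lemma~\ref{space}, and let $a\in U$
satisfy $a^t\Sigma_1a\le1$. From a point of $U$ within $2B$ of $a$ we can
obtain a point of $U$ within $B$ of $a$.
\end{lemma}

\begin{proof}
Let $v\in U$, $h=a-v$ and $B<|h|\le2B$. Then $q=h^tSh/2$ satisfies
$\log(16/\alpha)\le q\le4B^2$. Put $D=2\lceil14B^2\rceil$, so that
$2^{-D}e^{4q}\le\alpha/32$. Take the cutoff of Lemma~\ref{filter} with
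$\rho=2R+2$. We claim that
\begin{equation}\label{large}
|\ip{T_s(y),h^{\otimes s}}|>2^{-s}\quad\text{for some }1\le s\le D
\text{ and }y\in\{0,v\}.
\end{equation}
Suppose not, and consider the entire function
\[
F(\theta)=e^{q\theta^2}\sum_{s=0}^D\ip{T_s(v),h^{\otimes s}}\theta^s
=\sum_{s\ge0}m_s\theta^s .
\]
Then $|F(i)|\le2e^{-q}\le\alpha/8$, and $|m_s|\le2^{-s}e^{4q}$ for all $s$. By
\eqref{invert},
\[
m_s=\E_\mu\big[\psi e^{iv\cdot x}(h\cdot x)^s\big]/s!\qquad(s\le D).
\]
The same computation with $y=0$ gives
$\E_\mu[\psi\,(h\cdot x)^D]/D!\le2^{-D}e^{4q}$. Since $D$ is even,
$|e^{it}-\sum_{s<D}(it)^s/s!|\le t^D/D!$ for real $t$. Taking $t=h\cdot x$, we
get
\[
\big|\E_\mu[\psi e^{ia\cdot x}]-F(i)\big|
\le2^{-D}e^{4q}+\sum_{s\ge D}|m_s|\le\frac{3\alpha}{32}.
\]
So $|\E_\mu[\psi e^{ia\cdot x}]|<\alpha/4$, contrary to Lemma~\ref{positive}.
This proves \eqref{large}.

Consequently the real or the imaginary part $T$ of some $T_s(y)$ satisfies
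\[
|\ip{T,(h/|h|)^{\otimes s}}|\ge(8B)^{-s},\qquad|T|\le M^s,\qquad M\le L^{O(1)}.
\]
We guess which one, estimate it, and apply Lemma~\ref{descent} with
$\mathcal C=U$.
\end{proof}

\begin{algo}\
\begin{enumerate}
\item Obtain $S_0$ by Lemma~\ref{coarse};
\item Guess $\dim V$, and compute $U$ and $S$ by Lemma~\ref{space};
\item Set $v=0$ and $t=1$;
\item \textbf{While} $t<2B/\delta$: double $t$, and replace $v$ by the output
of Lemma~\ref{halve} started at $2v$;
\item Return $v/|v|$.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{normal}]
Let $n$ be the vector of Lemma~\ref{space}. Initially $|v-tn|=1\le B$. We
always have $t\le4B/\delta$, so $t\sigma\le1$ and Lemma~\ref{halve} applies to
$a=tn$. Hence every successful pass through the loop preserves $|v-tn|\le B$.
There are $O(L)$ passes, and at the end $|v/|v|-n|\le2B/t\le\delta$.
\end{proof}

\subsection{From Normal Vectors to the Bundle}\label{assemble}

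\begin{proof}[Proof of Theorem~\ref{main}]
Write $P_j=P_{V_j}$, and note that $l\le1/\alpha$. We use two simple facts.
First, for every unit vector $v$,
\begin{equation}\label{anti}
\gamma_{\Sigma_j}\{|v\cdot x|\le\zeta\}\le\zeta\sqrt\kappa/|P_jv| .
\end{equation}
Second, for $i\ne j$ let $b_{ij}\in V_j^\perp$ be a top right singular vector
of $P_iP_j^\perp$. By \eqref{sep},
\begin{equation}\label{generic}
|P_in|\ge\Delta\,|b_{ij}\cdot n|\qquad(n\in V_j^\perp).
\end{equation}

\emph{Case (1).} Put $\delta=\eps Q^{-13}$. Since $4B\le Q$,
Theorem~\ref{normal} applies to every component. Call a unit vector a
\emph{$j$-normal} if it is within $\delta$ of $V_j^\perp$. Let $\LL$ be the
list of outputs of $\exp(L^{O(1)})$ independent runs. With probability at least
$0.99$, for every $j$:
\begin{enumerate}
\item[(a)] $\LL$ contains a $j$-normal $v_j$ with $|P_iv_j|\ge Q^{-3}$ for all
$i\ne j$;
\item[(b)] for every unit $b\in V_j^\perp$, $\LL$ contains a $j$-normal $v$
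with $|b\cdot v|\ge Q^{-2}/2$.
\end{enumerate}
For (a) use the vectors $b_{ij}$ and \eqref{generic}. For (b) take a union
bound over a $Q^{-3}$-net of at most $(3Q^3)^N$ unit vectors. Below,
probabilities under $\mu$ are estimated from fresh samples. With probability at
least $0.99$ all these estimates have error at most $\alpha/20$.

We first build a candidate subspace from each $v\in\LL$. Let
$A_v=\{x:|v\cdot x|\le Q\delta\}$, and let $\LL_v$ consist of the $v'\in\LL$
for which the estimate of $\mu(A_v\cap A_{v'})$ is at least $\alpha/2$.
Starting from $K=0$, add $v'v'^t$ to the matrix $K$ as long as some
$v'\in\LL_v$ has $v'^t(K+Q^{-5}I)^{-1}v'>1$. Each addition at least doubles
$\det(K+Q^{-5}I)$. After $k$ additions we thus have $2^k\le(1+kQ^5)^N$, so
there are at most $Q^2$ of them. Let $W_v$ be the span of the eigenvectors of
the final $K$ with eigenvalue below $Q^{-5}/2$.

Consider $v=v_j$. Every $j$-normal $v'$ has
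$\gamma_{\Sigma_j}(A_{v'})\ge0.99$, so $\LL_v$ contains all $j$-normals of
$\LL$. By (a) and \eqref{anti}, the other components give $A_v$ mass at most
$\alpha/100$. So every $v'\in\LL_v$ has
$\gamma_{\Sigma_j}(A_{v'})\ge\alpha/3$, and $|P_jv'|\le Q^2\delta$ by
\eqref{anti}. It follows that $\|K-P_j^\perp KP_j^\perp\|\le2Q^4\delta$. For a
unit vector $b\in V_j^\perp$, property (b), the stopping rule and the
Cauchy--Schwarz inequality give $Q^{-4}/4\le b^tKb+Q^{-5}$, so
$b^tKb\ge Q^{-5}$. The Davis--Kahan theorem now yields
\begin{equation}\label{candidate}
\|P_{W_{v_j}}-P_j\|\le Q^{10}\delta .
\end{equation}

It remains to discard the spurious candidates. Write $W\prec_\eta W'$ if
$\|P_{W'}^\perp P_W\|\le\eta$. The parameters add when two such relations are
composed. For $\eta<1$ the relation implies $\dim W\le\dim W'$, and in case of
equality $\|P_W-P_{W'}\|\le\eta$. Accept a candidate $W$ if the estimate of
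$\mu\{d(x,W)\le Q^{11}\delta\}$ is at least $\alpha/2$. By \eqref{candidate}
and Markov's inequality, every $W_{v_j}$ is accepted. If $W$ is accepted, then
some $\gamma_{\Sigma_i}$ gives this set mass at least $0.4\alpha$. Applying
\eqref{anti} to the unit vectors of $W^\perp$, we get $V_i\prec_\eta W$, where
$\eta=Q^{12}\delta\le\min(\eps,\Delta/100)$.

Go through the accepted candidates in order of increasing dimension, and keep
$W$ unless $W'\prec_{\Delta/2}W$ for some $W'$ already kept. We show by
induction that every kept subspace is within $\eta$ of some $V_i$. Under the
induction hypothesis, once $W_{v_j}$ has been examined, some kept subspace is
within $\eta$ of $V_j$. Indeed, either $W_{v_j}$ is kept, or it is rejected
because of a subspace within $\eta$ of some $V_i$. In the latter case
$V_i\prec_{\Delta/2+2\eta}V_j$, so $i=j$. Now let $W$ be the next candidate,
with $V_i\prec_\eta W$. If $\dim V_i=\dim W$, then $W$ is within $\eta$ of
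$V_i$. Otherwise $W_{v_i}$ was examined earlier, so $W'\prec_{2\eta}W$ for a
kept $W'$, and $W$ is rejected. This completes the induction. Two subspaces
within $\eta$ of the same $V_j$ cannot both be kept, so the kept subspaces
solve Problem~\ref{p1}.

\emph{Case (2).} Apply case (1) with accuracy $Q^{-9}$. For each $j$ put
$v=Q^8P_{W_j}^\perp g$, with $g$ standard Gaussian. With probability at least
$0.99$ we have $|g|\le Q$ and $|b_{ij}\cdot g|\ge Q^{-2}$ for all $i\neq j$.
Then $|v-Q^8P_j^\perp g|\le1$. Hence $v^t\Sigma_jv\le4$, while
$v^t\Sigma_iv\ge Q^8$ for $i\ne j$ by \eqref{generic}. Consider the
characteristic function $\Phi(y)=\sum_iw_i\exp(-y^t\Sigma_iy/2)$ of $\mu_0$. At
$v$, the terms $i\ne j$ contribute at most $e^{-Q^2}$ to $\Phi$ and to its
first two derivatives, and $\Phi(v)\ge\alpha e^{-2}$. So
\[
\|\Sigma_j+\nabla^2\log\Phi(v)\|\le e^{-Q^2/2}.
\]
Empirical averages of $e^{iv\cdot x}$, $xe^{iv\cdot x}$ and $xx^te^{iv\cdot x}$
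over $(Q/\eps)^{O(1)}$ untruncated samples therefore determine $\Sigma_j$
within $\eps/(10\kappa)$. The eigenvectors with eigenvalue above $1/(2\kappa)$
span the required subspace.

\emph{The noiseless case.} Apply case (1) with accuracy $Q^{-8}$ and draw
$\lceil Q^2\rceil$ new samples. By \eqref{sep}, \eqref{anti} and Chebyshev's
inequality, the following holds with probability at least $0.99$: each
component supplies at least $N$ samples, and each sample has norm at most $Q^2$
and distance at least $Q^{-5}$ from every $V_i$ other than its own. Assigning
each sample to the nearest $W_j$ then gives the true partition, and almost
surely the $j$-th class spans $V_j$.
\end{proof}

\section{The Ill-Conditioned Case and Statistical Queries}\label{lower}

A \emph{statistical query} of tolerance $\zeta$ is a function
$q:\R^N\to[-1,1]$, and an oracle answers it with any number within $\zeta$ of
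$\E_\mu q$ \cite{Kea98}. The algorithm of Theorem~\ref{normal} uses the data
only through $\exp(L^{O(1)})$ such queries, of tolerance $\exp(-L^{O(1)})$. The
next theorem shows that for algorithms of this kind an exponential dependence
on $\kappa$ cannot be avoided.

\begin{theorem}\label{hard}
Let $c=1/200$ and let $N$ be large. There are a finite set $\NN$ of unit
vectors and mixtures $\mu_n$, $n\in\NN$, with the following properties.
\begin{enumerate}
\item Each $\mu_n$ is a mixture of $N^{O(1)}$ centered Gaussians with
covariances at most $I$. One of them has weight at least $N^{-O(1)}$, and its
covariance is $(N+1,e^{-cN})$-adapted to $n^\perp$.
\item Let $n$ be uniform in $\NN$. For a suitable oracle, an algorithm that
makes at most $e^{cN}$ queries to $\mu_n$, of tolerance $e^{-cN}$, returns a
vector within $1/4$ of $\pm n$ with probability at most $e^{-cN}$.
\end{enumerate}
\end{theorem}

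The notation of this section is independent of the previous ones. Let
$\sigma=e^{-cN}$, fix $n\in\{\pm N^{-1/2}\}^N$, and write $z=n\cdot x$. Let
$\gamma_s$ be the Gaussian density with covariance $sI$, let $\gamma=\gamma_1$,
and let $g$ be a standard normal variable. Mixtures are identified with their
densities and need not have mass one. Error terms in identities between
densities are measured in $L^1(\R^N)$.

\subsection{An Identity between Centered Mixtures}
For a smooth function $F$ on $[0,\infty)$ that is bounded together with its
derivatives, a change of variables gives
\begin{equation}\label{scaling}
\int_0^\infty\big(F(y\tau)-F(0)-y\tau F'(0)1_{\tau<1}\big)\frac{d\tau}{\tau^2}
=yJ(F)-F'(0)\,y\log y\qquad(y\ge0),
\end{equation}
where $J(F)$ is the value of the integral at $y=1$. For a coordinate vector
$e_a$ take $F(\tau)=\frac12\sum_\pm\gamma(x\pm\sqrt\tau e_a)$, so that
$F'(0)=\frac12\partial_a^2\gamma(x)$. Define
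\[
A_{a,\tau}(x)=F(z^2\tau)=\tfrac12\sum_\pm\gamma(x\pm\sqrt\tau\,ze_a),\qquad
B_{a,\tau}(x)=\E F(g^2\tau).
\]
The first is an average of two sheared Gaussians. The second is the Gaussian
density with covariance $I+\tau e_ae_a^t$, and it does not depend on $n$. Put
$E_a(\tau)=A_{a,\tau}-z^2B_{a,\tau}-(1-z^2)\gamma$ and $c_0=\E[g^2\log g^2]$.
Using \eqref{scaling} with $y=z^2$ and with $y=g^2$, we get
\begin{equation}\label{exact}
\int_0^\infty E_a(\tau)\frac{d\tau}{\tau^2}
=z^2(c_0-\log z^2)\,\tfrac12\partial_a^2\gamma .
\end{equation}

The measure $\tau^{-2}d\tau$ is infinite near $0$, and we replace it by a
finite one. The function $E_a(\tau)$ is holomorphic and bounded in $L^1$ by an
absolute constant for complex $|\tau|\le1/16$. For $B_{a,\tau}$ this is clear
from the formula for its density. For $A_{a,\tau}$ it follows from
$|A_{a,\tau}|\le\gamma\exp(\frac9{32}|x'|^2)$, where $x'$ is the projection of
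$x$ onto the plane spanned by $n$ and $e_a$. Since $E_a(0)=E_a'(0)=0$, the same
is true of $E_a(\tau)/\tau^2$. So the $N$-point Gauss--Legendre rule, which is
exact in degrees below $2N$, integrates this function over $[0,1/64]$ with
error $O(16^{-N})$. Its weights $\omega_k$ are positive and its nodes satisfy
$\tau_k=\Omega(N^{-2})$. Let
\[
\pi=\sum_k\omega_k\tau_k^{-2}\delta_{\tau_k}+\tau^{-2}1_{\tau>1/64}\,d\tau,\qquad
\mathcal A=\sum_a\int A_{a,\tau}d\pi,\qquad
\mathcal B=\sum_a\int B_{a,\tau}d\pi,
\]
and $K=N\pi((0,\infty))=O(N^5)$. Summing \eqref{exact} over $a$ gives
\begin{equation}\label{summed}
\mathcal A-z^2\mathcal B=K(1-z^2)\gamma
+z^2(c_0-\log z^2)\,\tfrac12\sum_a\partial_a^2\gamma+O(N16^{-N}).
\end{equation}

Next we remove the factor $z^2$ in front of $\mathcal B$, and the Laplacian.
Let $M=N^{15}$ and
\[
\chi(y)=\frac{M}{M+y}=\int_0^\infty e^{-\lambda y}Me^{-M\lambda}d\lambda,\qquad
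\TT f(x)=\int_0^1s^{-N/2}f(x/\sqrt s)\,\frac{ds}{\sqrt s}.
\]
Both multiplication by $\chi(z^2)$ and the operator $\TT$ preserve mixtures of
centered Gaussians, and $\TT$ has norm $2$ on $L^1$. Define
\begin{align*}
r_0(y)&=\chi\,y(\log y-c_0),\\
r_1(y)&=yr_0'-\tfrac12r_0-K\chi(1-y)\\
&=(\chi^2-\tfrac12\chi)\,y(\log y-c_0)+\chi y-K\chi(1-y),
\end{align*}
where $\chi=\chi(y)$. The heat equation and an integration by parts give, for
$z\ne0$,
\[
\TT\Big[r_0(z^2)\tfrac12\sum_a\partial_a^2\gamma\Big]
=\int_0^1\sqrt s\,r_0(z^2/s)\,\partial_s\gamma_s\,ds
=r_0(z^2)\gamma+\TT\big[(yr_0'-\tfrac12r_0)(z^2)\gamma\big].
\]
Multiply \eqref{summed} by $\chi(z^2)$, use $(z^2+M)\chi(z^2)=M$, and apply
$\TT$. The result is
\begin{equation}\label{identity}
\TT\big[\chi(z^2)(\mathcal A+M\mathcal B)\big]+r_0(z^2)\gamma
+\TT\big[r_1(z^2)\gamma\big]=M\,\TT\mathcal B+O(N16^{-N}).
\end{equation}
The first term is a mixture of centered Gaussians, and the right side does not
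depend on $n$.

\subsection{Matching Moments}
The singularity $y\log y$ of $r_0$ and $r_1$ leaves room for a component of
very small variance. Let $\varphi_\tau$ be the centered normal density on $\R$
with variance $\tau$.

\begin{lemma}\label{moments}
Let $\Lambda=N^{40}$ and $r\in\{r_0,r_1\}$. There is a positive measure $\nu$
on $[\sigma^2,3/2]$, with at most $N+2$ atoms, mass at most $2\Lambda$ and
$\nu(\{\sigma^2\})\ge N^{-4}$, such that
\[
\varrho(z)=\int\frac{\varphi_\tau(z)}{\varphi_1(z)}\,d\nu(\tau)-\Lambda-r(z^2)
\]
satisfies $\E[\varrho(g)g^k]=0$ for $k\le2N$, and
$\E\varrho(g)^2\le N^{O(1)}/\sigma$.
\end{lemma}

\begin{proof}
For a function $h(y)$ define a linear functional on the polynomials $p(\tau)$
of degree at most $N$ by $\ell_h(\tau^k)=\E[h(g^2)g^{2k}]/(2k-1)!!$. We claim
that
\begin{equation}\label{dual}
\ell_r(p)+\Lambda p(1)-N^{-4}p(\sigma^2)\ge0
\quad\text{whenever }p\ge0\text{ on }[\sigma^2,3/2].
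\end{equation}
By the theorems of M.~Riesz and Carath\'eodory, the left side is then the
integral of $p$ against a positive measure on this interval with at most $N+1$
atoms. Adding $N^{-4}\delta_{\sigma^2}$ gives $\nu$. Its mass is
$\Lambda+\ell_r(1)\le2\Lambda$. The even moments of $\varrho$ vanish by
construction and the odd ones by symmetry. The last bound follows from
$\int\varphi_\tau^2/\varphi_1=(\tau(2-\tau))^{-1/2}$.

To prove \eqref{dual}, normalize $\max_{[0,1]}|p|=1$. By the inequalities of
Markov and Chebyshev for polynomials, $|p'|\le2N^2$ on $[0,1]$ and
$|p''|=O(N^4)$ on $[0,1+N^{-2}]$. Put $t=1/(1+2\lambda)$. A change of variables
gives
\begin{equation}\label{tilt}
\ell_{e^{-\lambda y}h(y)}(p)=\sqrt t\;\ell_{h(ty)}\big(p(t\,\cdot)\big).
\end{equation}
Also $\ell_1(p)=p(1)$ and $\ell_y(p)=p(1)+2p'(1)$. From \eqref{scaling} with
$F(\lambda)=e^{-\lambda}$ we get, for an absolute constant $c_1$,
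\begin{equation}\label{ylogy}
\ell_{y\log y}(p)=\int_0^\infty
\big(\sqrt t\,p(t)-p(1)+\lambda\ell_y(p)1_{\lambda<1}\big)
\frac{d\lambda}{\lambda^2}+c_1\ell_y(p).
\end{equation}
The integrand, including the factor $\lambda^{-2}$, is $O(N^4)$ for
$\lambda<1$. So for $h\in\{1,y,y\log y\}$ the functional $\ell_h$ has norm
$O(N^4)$ with respect to the maximum on $[0,1]$. By \eqref{tilt},
$\ell_{e^{-\lambda y}h}(p)=\ell_h(p)+O(N^6\lambda)$ for these $h$. Now $\chi$
and $\chi^2$ are averages of the functions $e^{-\lambda y}$, in which $\lambda$
has mean $1/M$ and $2/M$. Hence replacing $\chi$ by $1$ in $r$ changes
$\ell_r(p)$ by $O(KN^6/M)$, and
\begin{equation}\label{reduce}
\ell_r(p)=\beta\,\ell_{y\log y}(p)+O(N^5)\big(|p(1)|+|p'(1)|\big)+O(N^{-4}),
\qquad\beta\in\{1,\tfrac12\}.
\end{equation}
In particular $\ell_r(p)=O(N^7)$, which proves \eqref{dual} if
$p(1)\ge N^{-30}$.

Suppose that $p(1)<N^{-30}$. Since $p(1\pm N^{-17})\ge0$, Taylor's formula
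gives $p'(1)=O(N^{-13})$. The range $\lambda<N^{-8}$ contributes $O(N^{-4})$ to
\eqref{ylogy}. Changing variables in the remaining range, we get
\[
\ell_{y\log y}(p)=2\int_0^{1/(1+2N^{-8})}\frac{\sqrt t\,p(t)}{(1-t)^2}\,dt+O(N^{-4}).
\]
We have $p\ge-2N^2\sigma^2$ on $[0,\sigma^2]$ and $p\ge0$ on $[\sigma^2,1]$.
So $p$ attains the value $1$ in $[0,1]$, and $p\ge1/2$ on a subinterval of
length $1/(4N^2)$. The integral is therefore $\Omega(N^{-3})$. By
\eqref{reduce}, $\ell_r(p)\ge N^{-4}$ for large $N$, and \eqref{dual} follows.
\end{proof}

Let $\nu_k,\varrho_k$ correspond to $r_k$, $k=0,1$. They do not depend on $n$.
Let $\Psi_k$ be the mixture, with respect to $\nu_k$, of the Gaussians with
covariance $I-(1-\tau)nn^t$. Thus
$\Psi_k=(\Lambda+r_k(z^2)+\varrho_k(z))\gamma$. Put
\[
f_n=\TT\big[\chi(z^2)(\mathcal A+M\mathcal B)+\Psi_1\big],\qquad
f_*=M\,\TT\mathcal B+\Lambda\TT\gamma+\Lambda\gamma .
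\]
Then \eqref{identity} becomes
\begin{equation}\label{hidden}
f_n+\Psi_0=f_*+\varrho_0(z)\gamma+\TT[\varrho_1(z)\gamma]+O(N16^{-N}).
\end{equation}

\subsection{Reduction to Polynomially Many Components}

\begin{lemma}\label{finite}
The mixture $f_n$ has mass $N^{O(1)}$, and it is within $e^{-N/3}$ in $L^1$ of
a mixture of $N^{O(1)}$ centered Gaussians.
\end{lemma}

\begin{proof}
The inverse covariance of a component of $f_n$ is $s^{-1}$ times one of the
matrices
\[
(I+\theta e_an^t)^t(I+\theta e_an^t)+2\lambda nn^t\quad(\theta=\pm\sqrt\tau),
\qquad(I+\tau e_ae_a^t)^{-1}+2\lambda nn^t,
\]
or $s^{-1}$ times one of the at most $N+2$ matrices coming from $\Psi_1$. The
function $e^{-\lambda z^2}\gamma(x+\theta ze_a)$ has integral
$((1+\theta n_a)^2+2\lambda)^{-1/2}\le\lambda^{-1/2}$. This gives the bound on
the mass. It also shows that we lose mass at most $N^{O(1)}e^{-N/2}$ by keeping
only the components with
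\[
s\ge e^{-N},\qquad e^{-N}\le\lambda\le e^N,\qquad\tau\le e^N,\qquad
|1+\theta n_a|\ge e^{-N}.
\]
Divide these into $N^{O(1)}$ cells. In a cell the type of the matrix, the index
$a$ and the sign of $1+\theta n_a$ are fixed, and each of $\log s$,
$\log\lambda$, $\log(1+\tau)$ and $\log|1+\theta n_a|$ that occurs varies by at
most $N^{-2}$. We have $|n_a|=N^{-1/2}$ and
\[
(I+\theta'e_an^t)(I+\theta e_an^t)^{-1}
=I+\frac{\theta'-\theta}{1+\theta n_a}\,e_an^t .
\]
So the inverse covariances $\Pi$ in a cell satisfy
$(1-\eta)\Pi_*\preceq\Pi\preceq(1+\eta)\Pi_*$, where $\Pi_*$ is one of them and
$\eta=O(N^{-3/2})$.

The Gaussian density for $\Pi$ is the one for $\Pi_*$, multiplied by a constant
at most $2$ and by $\exp(-x^t(\Pi-\Pi_*)x/2)$. Absorb the constant into the
mixing measure. Replacing the exponential by its Taylor polynomial of degree
$N$ causes an error of at most $2^{-N}(1-2\eta)^{-N/2}=O(2^{-N})$ per unit
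mass. The matrices $\Pi$ of the cell lie in the span of $I$, $nn^t$,
$e_ae_a^t$ and $e_an^t+ne_a^t$. By Carath\'eodory's theorem we can replace the
mixing measure on the cell by a positive one with $O(N^4)$ atoms and the same
moments of degree at most $N$ in $\Pi$. Summing over the cells proves the
lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hard}]
Let $\tilde f_n$ be the mixture of Lemma~\ref{finite} and
$\omega(x)=\exp(-|x|^2/2N)$. Let $\mu_n$ and $\mu_*$ be the probability
measures with densities proportional to $\omega(\tilde f_n+\Psi_0)$ and
$\omega f_*$. Multiplication by $\omega$ adds $I/N$ to each inverse covariance,
so all covariances in $\mu_n$ are at most $NI$. The atom of $\nu_0$ at
$\sigma^2$ keeps at least the fraction $(1+1/N)^{-N/2}$ of its mass. It gives a
component of weight at least $N^{-O(1)}$, with variance $N/(N+1)$ on $n^\perp$
and at most $\sigma^2$ along $n$. Thus (1) holds after the change of scale
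$x\mapsto x/\sqrt N$, which has no effect on (2).

By Hoeffding's inequality there is a set $\NN\subset\{\pm N^{-1/2}\}^N$ of size
$\lfloor e^{10cN}\rfloor$ with $|n\cdot n'|\le1/2$ for $n\ne n'$. The Hermite
expansion of $\varrho_k$ starts above degree $2N$, so
\[
\Big|\int\varrho_k(n\cdot x)\varrho_k(n'\cdot x)\gamma\,dx\Big|
\le4^{-N}\E\varrho_k(g)^2\qquad(n\ne n').
\]
Hence the Gram matrix of the functions $\varrho_k(n\cdot x)$, $n\in\NN$, in
$L^2(\gamma)$ has norm at most $N^{O(1)}/\sigma$.

For a query $q$ put $q_0=q\omega$ and
$q_1(x)=\int_0^1q_0(\sqrt s\,x)s^{-1/2}ds$. Both are bounded by $2$. By
\eqref{hidden},
\[
\int q\omega(\tilde f_n+\Psi_0-f_*)\,dx
=\sum_{k=0}^1\int q_k(x)\varrho_k(n\cdot x)\gamma\,dx+O(e^{-N/3}).
\]
By the bound on the Gram matrix, the squares of the integrals on the right have
sum at most $N^{O(1)}/\sigma$ over $n\in\NN$. So the left side exceeds
$e^{-cN}/2$ in absolute value for at most $N^{O(1)}e^{3cN}$ vectors $n$. Apply
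this to $q$ and to the constant $1$, and note that $\int\omega f_*\ge1$. It
follows that $|\E_{\mu_n}q-\E_{\mu_*}q|\le e^{-cN}$ for all but
$N^{O(1)}e^{3cN}$ vectors $n$.

Let the oracle answer $\E_{\mu_*}q$ whenever this is allowed, and fix the
random choices of the algorithm. For all but $N^{O(1)}e^{4cN}$ vectors $n$ it
receives the same answers, and so returns the same vector. That vector is
within $1/4$ of $\pm n$ for at most one $n\in\NN$. The probability of success
is therefore at most $N^{O(1)}e^{-6cN}\le e^{-cN}$.
\end{proof}

\section{Conclusions}

Theorem~\ref{main} shows that a union of subspaces can be learned from
well-conditioned Gaussian data in quasi-polynomial time. No initialization is
needed, and the only restriction on the arrangement is that no subspace be
nearly contained in another. For noiseless data of this kind, the optimal
bundle of \cite{ACM08} can be computed exactly. Theorems~\ref{normal}
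and~\ref{hard} identify conditioning as the obstacle to finding one subspace in
a centered Gaussian mixture. The cost is at most exponential in a power of
$\kappa\log(Q/\delta)$, and for statistical queries it can be exponential in
$\kappa$.

The exponent of the logarithm in our running time is large, and the algorithm
is not a practical one. We do not know whether polynomial time is possible for
arbitrary subspaces when $\kappa=1$, or whether Theorem~\ref{main} extends to
noise comparable to $\Delta$. The mixtures of Theorem~\ref{hard} may have
components of exponentially small weight, and they do not satisfy the
hypotheses of Problem~\ref{p1}. It is therefore also open whether the
dependence on $\kappa$ is needed when all the components are heavy and their
subspaces are separated.

\end{document}
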